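\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}

\begin{document}

\title[Necessary and Sufficient Conditions for Dispersion]{Dispersion Estimates for
One-Dimensional Schr\"odinger Equations: Necessary and Sufficient Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine when the $L^1\to L^\infty$ dispersion estimate holds for a one-dimensional Schr\"odinger operator
whose potential is integrable, up to a decaying term of bounded variation, and has a negative part with
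integrable first moment. For $V\ge0$ the answer is that $\int_{|x|>R}V\,dx$ must be $\mathcal O(1/R)$.
In general there is one more condition, on the solutions at zero energy. For potentials of arbitrary sign with
$\int_{|x|>R}|V|\,dx=\mathcal O(1/R)$ the dispersion estimate is equivalent to the corresponding bound for the
heat semigroup. We also obtain the weighted $t^{-3/2}$ decay in the non-resonant case with one moment of the
potential instead of two.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Schr\"odinger equation on the line,
\begin{equation}\label{Schr}
\I\dot\psi(x,t)=H\psi(x,t),\quad H:=-\frac{d^2}{dx^2}+V(x),\quad (x,t)\in\R^2,
\end{equation}
with a real potential of the form
\begin{equation}\label{class}
V=V_s+V_l,\qquad V_s,\,V_l'\in L^1(\R),\qquad V_l(x)\to0\ \text{ as } x\to\pm\infty.
\end{equation}
This standing assumption admits every integrable potential and, after mollification, every potential of bounded
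variation which vanishes at infinity. Under \eqref{class} the form domain of $H$ is $H^1(\R)$, the spectrum is
purely absolutely continuous on $(0,\infty)$, and it is discrete on $(-\infty,0)$ (see \cite{Weid}).
Thus the projection $P_c$ onto the continuous subspace is the spectral projection of $(0,\infty)$.
We ask for which potentials
\begin{equation}\label{full}
\Vert \E^{-\I tH}P_c\Vert_{L^1\to L^\infty}=\mathcal{O}(t^{-1/2}),\quad t\to\infty.
\end{equation}

Let $L^p_\sigma$ be the space with norm $\|(1+|x|)^\sigma f\|_{L^p}$, let $V^\pm=\max(\pm V,0)$, and put
\[
M(V)=\sup_{R>0}\,R\int_{|x|>R}|V(x)|\,dx .
\]
This quantity is invariant under the scaling $V\mapsto\lambda^{-2}V(\cdot/\lambda)$. It is finite if
$V\in L^1_1$, and also if $|V(x)|\le C(1+|x|)^{-2}$. Its finiteness implies $V\in L^1$.

Our main result answers the question whenever the negative part of $V$ is in $L^1_1$.

\begin{theorem}\label{Main}
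Let $V^-\in L^1_1(\R)$. Then \eqref{full} holds if and only if both of the following conditions are satisfied:
\begin{enumerate}
\item[(i)] $M(V)<\infty$;
\item[(ii)] every solution of $-u''+Vu=0$ which tends to zero as $|x|\to\infty$ is $\mathcal O(|x|^{-1})$.
\end{enumerate}
In particular, for $V\ge0$ the decay \eqref{full} is equivalent to $M(V)<\infty$.
\end{theorem}

Under condition (i) no restriction on the negative part is needed for a characterization.
Let $\Psi(x,k)\in\C^2$, $k>0$, be the pair of scattering solutions, see \eqref{scat} below.

\begin{theorem}\label{Main-eq}
Let $M(V)<\infty$. Then the following are equivalent:
\begin{enumerate}
\item[(a)] the decay \eqref{full} holds;
\item[(b)] $\Vert \E^{-tH}P_c\Vert_{L^1\to L^\infty}\le C t^{-1/2}$ for all $t>0$;
\item[(c)] $\Psi$ is bounded on $\R\times(0,\infty)$;
\item[(d)] $\Vert \E^{-\I tH}P_cf\Vert_{L^4(\R;L^\infty)}\le C\|f\|_{L^2}$ for all $f\in L^2$.
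\end{enumerate}
If they hold, then
\begin{equation}\label{full-all}
\Vert \E^{-\I tH}P_c\Vert_{L^1\to L^\infty}\le C|t|^{-1/2},\quad t\ne0,
\end{equation}
where $C$ depends only on upper bounds for $M(V)$ and for the constant in {\rm(b)}.
\end{theorem}

\begin{corollary}\label{cor}
The estimate \eqref{full-all} holds in each of the following cases:
\begin{enumerate}
\item[i)] $V\in L^1_1$, with $C$ depending only on $\int|x||V(x)|\,dx$;
\item[ii)] $V\ge0$ and $M(V)<\infty$, with $C$ depending only on $M(V)$;
\item[iii)] $M(V)<\infty$, and $V$ is nondecreasing near $+\infty$ and nonincreasing near $-\infty$.
\end{enumerate}
\end{corollary}

For $V\in L^1_1$ the non-resonant case is the one in which $-u''+Vu=0$ has no nontrivial bounded solution.

\begin{theorem}\label{Main-new}
Let $V\in L^1_1(\R)$. In the non-resonant case
\begin{equation}\label{full-new}
\Vert \E^{-\I tH}P_c\Vert_{L^1_1\to L^\infty_{-1}}\le C|t|^{-3/2},\quad t\ne0.
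\end{equation}
\end{theorem}

After the work of Weder \cite{wed}, Goldberg and Schlag \cite{GS} proved \eqref{full} for non-resonant
$V\in L^1_1$ and for all $V\in L^1_2$. Egorova, Kopylova, Marchenko, and Teschl \cite{EKMT} proved it for all
$V\in L^1_1$. Their theorem is contained in Theorem~\ref{Main}, since for $V\in L^1_1$ no nontrivial solution at
zero energy vanishes at infinity. Corollary~\ref{cor}~i) adds that the constant stays bounded as the potential
passes through a resonance. Inverse-square tails have been treated on the line by Schlag, Soffer, and Staubach
\cite{SSS}, and on the half-line by Kova\v r\'\i k and Truc \cite{KoTr} and by Kostenko, Teschl, and Toloza
\cite{KTT}. In these papers the potential is an exact multiple of $x^{-2}$ up to terms of faster decay.
We require neither asymptotics nor smoothness.

For slower decay, Hoshiya and Taira \cite{HT} recently proved \eqref{full} for smooth attractive potentials such
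as $-(1+x^2)^{-\mu/2}$, $0<\mu<2$. They also outlined a possible proof for the repulsive potentials
$V=c(1+x^2)^{-\mu/2}$, $c>0$, and left its justification as a problem. Theorem~\ref{Main} shows that for these
repulsive potentials \eqref{full} is false for all $0<\mu<2$ and true for all $\mu\ge2$. The result of \cite{HT}
shows in turn that the assumption on $V^-$ cannot be dropped from Theorem~\ref{Main}. We have no criterion for
the case in which both $M(V)=\infty$ and $V^-\notin L^1_1$.

Condition (ii) is empty for $V\ge0$, because $|u|$ is then convex. It is not empty in general. For
\[
V(x)=\alpha\,\frac{(\alpha+1)x^2-1}{(1+x^2)^2},\qquad u(x)=(1+x^2)^{-\alpha/2},
\]
the decay \eqref{full} fails if $0<\alpha<1$ and holds if $\alpha\ge1$. In three dimensions Goldberg \cite{gold3}
found a related effect: a zero eigenvalue does not destroy dispersion if the eigenfunctions decay fast enough.

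The decay \eqref{full-new} is due to Schlag \cite{schlag} for $V\in L^1_4$, to Goldberg \cite{gold} for
$V\in L^1_3$, and to Mizutani \cite{M11} for $V\in L^1_2$; another proof for $V\in L^1_2$ is in \cite{EKMT}.
Theorem~\ref{Main-new} reaches the scale-invariant condition, as Beceanu and Goldberg \cite{BG} did for the
$t^{-3/2}$ decay in three dimensions.

By interpolation, \eqref{full-all} gives the $L^{p'}\to L^p$ decay $|t|^{-1/2+1/p}$ for $2\le p\le\infty$, and by
\cite{KT} it gives all Strichartz estimates. From \eqref{full-new} we get the decay $|t|^{-3/2}$ from
$L^2_\sigma$ to $L^2_{-\sigma}$ for every $\sigma>3/2$.

We take from \cite{GS} and \cite{EKMT} the idea of estimating scattering data in a Wiener algebra. For our
potentials the Jost solutions need not have a limit at zero energy, so we work at one frequency $\lambda$ at a
time. The potential is a small perturbation in the region $|x|\gg1/\lambda$. In the remaining region the bound
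(b) excludes almost bound states, which makes the solutions analytic in the energy. This is carried out in
Section~\ref{wa-sec} and applied in Sections~\ref{ll-sec} and \ref{lln-sec}. The necessity of (i) is derived in
Section~\ref{char-sec} from a differential inequality for Dirichlet eigenvalues.

\section{Continuity properties of the scattering solutions}\label{wa-sec}

Let $\cA$ be the Banach algebra of functions $g(k)=\int_\R\E^{\I kp}d\mu_g(p)$, where $\mu_g$ is a finite complex
measure. Besides the norm we use seminorms which measure the tails of $\mu_g$:
\[
\|g\|_\cA=|\mu_g|(\R),\qquad \|g\|_P=\int_\R\omega_P\,d|\mu_g|,\qquad \omega_P(p)=\min(1,p^2/P^2),\quad P>0 .
\]
Both are invariant under complex conjugation, and $\|g\|_P\le C(g)P^{-2}$ for $g\in C_0^\infty$.
Since $\omega_P^{1/2}$ is subadditive,
\begin{equation}\label{prod}
\|g_1\cdots g_n\|_P\le n\sum_{j=1}^n\|g_j\|_P\prod_{i\ne j}\|g_i\|_\cA .
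\end{equation}

\begin{lemma}\label{lem:comp}
Let $\Phi$ be holomorphic with $|\Phi|\le K$ on $\{\xi\in\C^n:|\xi_j|<2r_j\}$, and let $\|g_j\|_\cA\le r_j$.
Then $g=\Phi(g_1,\dots,g_n)$ satisfies
\[
\|g\|_\cA\le 2^nK,\qquad \|g\|_P\le C_nK\sum_{j=1}^n r_j^{-1}\|g_j\|_P .
\]
\end{lemma}

\begin{proof}
The Taylor coefficient of $\xi^\nu$ is at most $K2^{-|\nu|}r^{-\nu}$. The monomial
$g_1^{\nu_1}\cdots g_n^{\nu_n}$ has norm at most $r^\nu$, and by \eqref{prod} its seminorm is at most
$|\nu|^2r^\nu\sum_jr_j^{-1}\|g_j\|_P$. Now sum over $\nu$.
\end{proof}

We use the following standard facts about $H$ (see \cite{Weid}, \cite{Ya}, and Levinson's theorem in
\cite{East}). Put $\Theta(x,k)=\int_0^x\sqrt{\max(k^2-V_l(s),0)}\,ds$. For $k>0$ the equation $H\psi=k^2\psi$ has
solutions $f_\pm(x,k)$, continuous in $(x,k)$, such that
\begin{equation}\label{Jost}
f_\pm=\E^{\pm\I\Theta}+o(1),\qquad f_\pm'=\pm\I k\E^{\pm\I\Theta}+o(1),\qquad x\to\pm\infty,
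\end{equation}
locally uniformly in $k$. They are boundary values of the Weyl solutions. With the Wronskian $W(f,g)=fg'-f'g$ and
$T(k)=2\I k/W(f_-,f_+)$, the scattering solutions are
\begin{equation}\label{scat}
\Psi=(\psi_+,\psi_-),\qquad \psi_\pm=Tf_\mp=\overline{f_\pm}+R_\pm f_\pm,\qquad |T|^2+|R_\pm|^2=1 .
\end{equation}
The spectral theorem takes the form
\begin{equation}\label{PP}
[F(H)P_c](x,y)=\frac1{2\pi}\int_0^\infty F(k^2)\,\Psi(x,k)\cdot\overline{\Psi(y,k)}\,dk,
\end{equation}
where $\Psi(x,k)\cdot\overline{\Psi(y,k)}$ is real. A different splitting in \eqref{class} changes $\psi_\pm$ only
by phase factors. If $V\in L^1$ we always take $V_l=0$, so that $f_\pm$ are the Jost solutions.

Every solution of $H\psi=k^2\psi$ can be written as $\psi=c_+\psi_++c_-\psi_-$, and by \eqref{scat} $c_\pm$ is the
coefficient of $\overline{f_\pm}$ when $\psi$ is expanded in the basis $\overline{f_\pm},f_\pm$. The function
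$\cE_\psi=(|\psi|^2+k^{-2}|\psi'|^2)^{1/2}$ satisfies $|\cE_\psi'|\le|V|\cE_\psi/(2k)$. If $M(V)\le M$, then
integration from $\pm\infty$ gives, for every $L>0$,
\begin{equation}\label{en}
\sup_{|x|\ge L}\cE_{\psi_\pm}(x)\le2\E^{M/(2kL)},\qquad |c_\pm|\le\E^{M/(2kL)}\cE_\psi(\pm L).
\end{equation}
In the same way $|\psi_\pm|\le2\exp(\|V\|_{L^1}/(2k))$, so only small $k$ matter in condition (c).

Let $\Pi_\lambda$ be the spectral projection of $H$ for $(0,\lambda^2]$. By \eqref{PP},
\begin{equation}\label{B}
B(V):=\sup_{x,\lambda}\frac1\lambda\int_0^\lambda|\Psi(x,k)|^2dk
=2\pi\sup_{\lambda>0}\frac1\lambda\|\Pi_\lambda\|_{L^1\to L^\infty}.
\end{equation}
We also put
\[
\rho_\lambda(x)=\min(1,\lambda|x|)+\Big(\frac1\lambda\int_0^{2\lambda}|\Psi(x,k)|^2dk\Big)^{1/2},\qquad
\Omega(s)=\int_\R\omega_s(x)|V(x)|\,dx .
\]
Then $\rho_\lambda\le1+\sqrt{2B(V)}$, and by Fubini's theorem
\begin{equation}\label{Omega}
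\Omega(s)=\frac2{s^2}\int_0^sr\int_{|x|>r}|V|\,dx\,dr\le\frac{2M(V)}s,\qquad
\int_0^\infty\Omega(s)\,ds=2\int_\R|x||V|\,dx .
\end{equation}

\begin{theorem}\label{MT}
Let $M(V)\le M$ and $B(V)\le B$. There are $\delta\in(0,\frac18]$ and $C$, depending only on $M$ and $B$, with
the following property. For all $x\in\R$, $\lambda>0$, and $\sigma\in\{\pm\}$ there are $a_\pm\in\cA$ such that
\[
\psi_\sigma(x,\lambda k)=\E^{\I\lambda k|x|}a_+(k)+\E^{-\I\lambda k|x|}a_-(k),\qquad|k-1|\le\delta,
\]
and
\[
\|a_\pm\|_\cA\le C\rho_\lambda(x),\qquad
\|a_\pm\|_P\le C\rho_\lambda(x)\big(P^{-2}+\lambda^{-1}\Omega(P/\lambda)\big),\quad P>0.
\]
\end{theorem}

\begin{proof}
Replacing $V$ by $\lambda^{-2}V(\cdot/\lambda)$ changes neither $M(V)$ nor $B(V)$ and reduces the claim to
$\lambda=1$. Write $\tau(P)=P^{-2}+\Omega(P)$. All constants in this proof depend only on $M$ and $B$.

{\it Step i)} We begin with the region $|x|\ge L$, where $L\ge\max(1,M)$. Put $h_\pm=\E^{\mp\I kx}f_\pm$ and fix
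$\zeta\in C_0^\infty$ with $\zeta(k)=1/(2\I k)$ on $[\frac12,2]$. For such $k$ the Volterra equation for $h_+$
gives
\begin{align*}
h_+(x,k)&=1+\sum_{n\ge1}\ \int\limits_{x=y_0<y_1<\dots<y_n}\ \prod_{j=1}^n
\zeta(k)\big(\E^{2\I k(y_j-y_{j-1})}-1\big)V(y_j)\,dy_j,\\
h_+'(x,k)&=-\int_x^\infty\E^{2\I k(y-x)}V(y)h_+(y,k)\,dy .
\end{align*}
We use the right-hand sides to extend $h_+$ and $h_+'$ to all real $k$. For $x\ge L$ the $n$th term has norm at
most $(2\|\zeta\|_\cA M/L)^n/n!$. Since $0\le y_j-y_{j-1}\le y_j$, the $j$th bracket has seminorm at most
$4\omega_P(y_j)$. So by \eqref{prod} the $n$th term has seminorm at most $C^n\tau(P)/n!$. The same applies to
$h_-$. Hence we can fix $L=L(M)$ such that for $\pm x\ge L$
\begin{equation}\label{ext}
\|h_\pm(x,\cdot)-1\|_\cA+\|h_\pm'(x,\cdot)\|_\cA\le\tfrac1{40},\qquad
\|h_\pm(x,\cdot)\|_P+\|h_\pm'(x,\cdot)\|_P\le C\tau(P).
\end{equation}

{\it Step ii)} For a function $u$ on $I=[-L,L]$ define the incoming and outgoing data
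$\alpha(u),\beta(u)\in\C^2$ by
\begin{equation}\label{ab}
\alpha_\pm(u)=\tfrac12(u\pm\I u')(\pm L),\qquad \beta_\pm(u)=\tfrac12(u\mp\I u')(\pm L).
\end{equation}
Let $\|\cdot\|$ be the norm of $L^2(I)$. If $-u''+(V-z)u=f\in L^2(I)$, then Green's formula reads
\begin{equation}\label{flux}
|\beta(u)|^2-|\alpha(u)|^2=-\im z\,\|u\|^2-\im\int_I\overline uf\,dx .
\end{equation}
We claim that for $z=1$
\begin{equation}\label{apriori}
\|u\|\le C\|f\|\qquad\text{if }\alpha(u)=0.
\end{equation}
Put $r=1/(4B+4)$ and $N=(\|u\|\|f\|)^{1/2}+\|f\|$. By \eqref{flux} the Cauchy data of $u$ at $\pm L$ are at most
$CN$. Since $\int_{|x|>r}|V|\le M/r$, Gronwall's inequality gives $|u|+|u'|\le CN$ for $r\le|x|\le L$. Take a
smooth $\chi$ with $\chi=1$ on $[-r,r]$ and support in $[-2r,2r]$. Then $\chi u$ is in the domain of $H$, and
\[
\|(1-\Pi_{\sqrt2})\chi u\|_{L^2}\le\|(H-1)\chi u\|_{L^2}\le CN .
\]
On the other hand, \eqref{B} and the Cauchy--Schwarz inequality give
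\[
\|\Pi_{\sqrt2}\,\chi u\|_{L^2}^2\le\frac{\sqrt2B}{2\pi}\|\chi u\|_{L^1}^2\le Br\|\chi u\|^2\le\tfrac14\|\chi u\|^2.
\]
Therefore $\|\chi u\|\le CN$. It follows that $\|u\|\le CN$, which proves \eqref{apriori}.

The bound \eqref{apriori} persists, with twice the constant, for $|z-1|\le\delta_0$ if
$\delta_0\in(0,\frac1{20}]$ is small. For these $z$ the map $\alpha$ is injective on the two-dimensional space of
solutions of $-u''+Vu=zu$. So there are unique solutions $v_\pm(\cdot,z)$ with $\alpha(v_+)=(1,0)$ and
$\alpha(v_-)=(0,1)$, and they are holomorphic in $z$. Let $S(z)$ be the matrix with columns $\beta(v_\pm)$. Then
$\beta(u)=S(z)\alpha(u)$ for all solutions $u$.

To bound $S$, take the solution with $\alpha_+=1$, $\beta_+=0$. By Gronwall's inequality it is bounded on
$[L/2,L]$ together with its derivative. Multiply it by a cutoff which equals $1$ near $L$ and vanishes for
$x\le L/2$, subtract the result from $v_+$, and apply \eqref{apriori}. This gives $\|v_+\|\le C$, and likewise
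$\|v_-\|\le C$. Now \eqref{flux} shows that $\|S(z)\|^2\le1+C|\im z|$. After decreasing $\delta_0$ we have
\begin{equation}\label{S}
\|S(z)\|\le2,\qquad|z-1|\le\delta_0 .
\end{equation}

{\it Step iii)} Let $\bv=(v_+,v_-)$. If $k>0$ and $|k^2-1|\le\delta_0$, the Cauchy data of $v_\pm(\cdot,k^2)$ at
both ends of $I$ are bounded by \eqref{S}. Hence \eqref{en} gives $|\bv(x,k^2)|\le C|\Psi(x,k)|$.
Lemma~\ref{lem:app} in the appendix carries this bound into the complex plane:
\begin{equation}\label{int}
|\bv(x,z)|\le C\rho_1(x),\qquad x\in I,\quad|z-1|\le\delta_0/2 .
\end{equation}

{\it Step iv)} It remains to match the two regions. Let $F_\pm=\E^{-\I kL}f_\pm$, and let $X$ and $Y$ be the
diagonal matrices with entries
\[
\alpha_\pm(F_\pm)=\tfrac12\big((1-k)h_\pm\pm\I h_\pm'\big),\qquad
\beta_\pm(F_\pm)=\tfrac12\big((1+k)h_\pm\mp\I h_\pm'\big),
\]
respectively, where $h_\pm$ and $h_\pm'$ are evaluated at $x=\pm L$. By \eqref{scat},
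$\psi_\sigma=c_\pm\overline{F_\pm}+d_\pm F_\pm$, with $c_\sigma=\E^{-\I kL}$ and $c_{-\sigma}=0$. Thus
\[
\alpha(\psi_\sigma)=\overline Yc+Xd,\qquad\beta(\psi_\sigma)=\overline Xc+Yd,
\]
and $\beta=S\alpha$ becomes
\[
\big(Y-S(k^2)X\big)d=\big(S(k^2)\overline Y-\overline X\big)c .
\]
Regard $k-1$ and the eight quantities $h_\pm-1$, $h_\pm'$, $\overline{h_\pm}-1$, $\overline{h_\pm'}$ as
independent complex variables. Let the first have modulus less than $\delta_0/6$ and the others modulus less than
$\frac1{20}$. On this polydisc $|k^2-1|\le\delta_0/2$, $\|X\|\le\frac18$, and $\|Y-1\|\le\frac18$. So
$\|Y-SX-1\|\le\frac38$ by \eqref{S}. Consequently $d$ and $\alpha(\psi_\sigma)$ are given by bounded holomorphic
functions of the nine variables.

Take $\chi\in C_0^\infty$ with $\chi=1$ on $[-1,1]$. The function $g_0(k)=(k-1)\chi((k-1)/\delta)$ equals $k-1$
for $|k-1|\le\delta$, and its norm is a fixed multiple of $\delta$. Choose $\delta\le\frac18$ such that
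$\|g_0\|_\cA\le\delta_0/12$. We substitute $g_0$ for the first variable and the functions from \eqref{ext} for the
others. For $|x|\le L$ we have
\[
\psi_\sigma(x,k)=\E^{\I k|x|}\Big[\E^{-\I k|x|}\alpha(\psi_\sigma)\cdot\bv(x,k^2)\Big],
\]
and the claim follows from \eqref{int} and Lemma~\ref{lem:comp}. For $\pm x>L$ we have $\rho_1(x)\ge1$ and
\[
\psi_\sigma(x,k)=\E^{\I k|x|}\,\E^{-\I kL}d_\pm h_\pm(x,k)+\E^{-\I k|x|}\,\E^{\I kL}c_\pm\overline{h_\pm(x,k)} .
\]
Here the claim follows from Lemma~\ref{lem:comp}, \eqref{ext}, and \eqref{prod}.
\end{proof}

\section{The Schr\"odinger equation}\label{ll-sec}

In this section we prove Theorem~\ref{Main-eq} and Corollary~\ref{cor}. By taking adjoints we may assume $t>0$.

Suppose that $M(V)\le M$ and $B(V)\le B$. With $\delta$ from Theorem~\ref{MT}, choose
$0\le\varphi\in C_0^\infty(1-\delta,1+\delta)$ such that $\int\varphi(k)\,dk/k=1$, and set
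\[
K_\lambda(t,x,y)=\frac1{2\pi}\int_0^\infty\E^{-\I tk^2}\varphi(k/\lambda)\,\Psi(x,k)\cdot\overline{\Psi(y,k)}\,dk .
\]
By \eqref{PP}, the operators with kernels $\int_\eps^{1/\eps}K_\lambda\,d\lambda/\lambda$ converge strongly to
$\E^{-\I tH}P_c$ as $\eps\to0$. It is therefore enough to estimate $\int_0^\infty|K_\lambda|\,d\lambda/\lambda$.

\begin{lemma}\label{lem:ker}
Let $\Sigma$ be the set of $\lambda>0$ such that $t\lambda<s<3t\lambda$ for one of the numbers $s=\pm|x|\pm|y|$,
and let $1_\Sigma$ be its indicator function. Then, with $C=C(M,B)$,
\[
|K_\lambda(t,x,y)|\le C\rho_\lambda(x)\rho_\lambda(y)\begin{cases}\lambda,&t\lambda^2\le1,\\
t^{-1/2}\big((t\lambda^2)^{-2}+\lambda^{-1}\Omega(t\lambda)+1_\Sigma(\lambda)\big),&t\lambda^2\ge1.\end{cases}
\]
\end{lemma}

\begin{proof}
Put $P=t\lambda^2$. By Theorem~\ref{MT} and \eqref{prod}, $K_\lambda$ is a sum of eight terms
\[
\frac\lambda{2\pi}\int_\R J(\lambda s+p)\,d\mu_a(p),\qquad J(q)=\int_\R\E^{-\I Pk^2+\I qk}\varphi(k)\,dk,
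\]
where $s=\pm|x|\pm|y|$ and
\[
\|a\|_\cA\le C\rho_\lambda(x)\rho_\lambda(y),\qquad
\|a\|_P\le C\rho_\lambda(x)\rho_\lambda(y)\big(P^{-2}+\lambda^{-1}\Omega(t\lambda)\big).
\]
The van der Corput lemma gives $|J|\le C\min(1,P^{-1/2})$. Since $\lambda P^{-1/2}=t^{-1/2}$, this settles the
cases $P\le1$ and $\lambda\in\Sigma$.

In the remaining case $|\lambda s-2P|\ge P$. If $|p|\le P/2$, the derivative of the phase in $J(\lambda s+p)$ has
modulus at least $P/4$ on the support of $\varphi$. Integration by parts then gives
$|J(\lambda s+p)|\le CP^{-3}$. The set $\{|p|>P/2\}$ has $|\mu_a|$-measure at most $4\|a\|_P$. So the term is
bounded by $C\lambda(P^{-3}\|a\|_\cA+P^{-1/2}\|a\|_P)$, as required.
\end{proof}

The next lemma holds for all potentials \eqref{class}.

\begin{lemma}\label{lem:nec}
If \eqref{full} holds, then $\Psi$ is bounded on $\R\times(0,\infty)$.
\end{lemma}

\begin{proof}
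Let $\Vert \E^{-\I tH}P_c\Vert_{L^1\to L^\infty}\le Dt^{-1/2}$ for large $t$. Take a real $f\in C_0^\infty$ and put
$c_\pm(k)=\int\overline{\psi_\pm(y,k)}f(y)\,dy$. It suffices to show that $|c_\pm(k_0)|\le CD\|f\|_{L^1}$ for every
$k_0>0$, with an absolute constant $C$. We treat $c_+$. The solution $\psi=c_+\psi_++c_-\psi_-$ is real, so
$\psi=c_+\overline{f_+}+\overline{c_+}f_+$.

Fix $0\le b\in C_0^\infty(-1,1)$ with $\int b=1$. For $0<\gamma\le\frac14$ put
$b_\gamma(E)=b((E/k_0^2-1)/\gamma)$. Choose $x_0$ such that $|V_l|\le k_0^2/2$ on $[x_0,\infty)$, and let
\[
\theta(x,E)=\int_{x_0}^x\sqrt{E-V_l(s)}\,ds,\qquad
F_x(E)=b_\gamma(E)\E^{-\I\theta(x,E)}=\int_\R g_x(t)\E^{-\I tE}dt .
\]
As $x\to\infty$, the function $\theta(x,E)/x$ tends to $\sqrt E$ with all derivatives in $E$, uniformly on the
support of $b_\gamma$. We evaluate $[F_x(H)f](x)$ in two ways.

First, \eqref{Jost} gives $\psi=\tilde c\,\E^{\I\theta}+\overline{\tilde c}\,\E^{-\I\theta}+o(1)$ with the continuous
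function $\tilde c(k)=\overline{c_+(k)}\E^{\I\Theta(x_0,k)}$. By \eqref{PP},
\[
[F_x(H)f](x)=\frac1{2\pi}\int_0^\infty b_\gamma(k^2)\E^{-\I\theta}\psi(x,k)\,dk\longrightarrow
\frac1{2\pi}\int_0^\infty b_\gamma(k^2)\tilde c(k)\,dk,\quad x\to\infty.
\]
Indeed, the term containing $\E^{-2\I\theta}$ tends to zero, as one sees by approximating $\tilde c$ by smooth
functions and integrating by parts.

Second, $[F_x(H)f](x)=\int g_x(t)[\E^{-\I tH}P_cf](x)\,dt$. The function $\E^{-\I tH}P_cf$ is bounded in $H^1$, and
hence in $L^\infty$, uniformly in $t$. Let $I_x=\{t:|t-x/(2k_0)|\le\gamma x/k_0\}$. On the support of $b_\gamma$ we
have $|\partial_E\theta-x/(2k_0)|\le\gamma x/(2k_0)+o(x)$. Two integrations by parts in
\[
g_x(t)=\frac1{2\pi}\int b_\gamma(E)\E^{\I(tE-\theta(x,E))}dE
\]
show that $g_x(t)=\mathcal O((x+|t|)^{-2})$ outside $I_x$. So these $t$ contribute $o(1)$. By Plancherel's theorem
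$\|g_x\|_{L^2}^2\le C\gamma k_0^2$, and for large $x$ the contribution of $I_x$ is at most
\[
D\|f\|_{L^1}\|g_x\|_{L^2}\Big(\int_{I_x}\frac{dt}t\Big)^{1/2}\le C\gamma k_0D\|f\|_{L^1}.
\]
Thus $|\int b_\gamma(k^2)\tilde c(k)\,dk|\le C\gamma k_0D\|f\|_{L^1}$. Divide by $\gamma k_0$ and let $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main-eq}]
Lemma~\ref{lem:nec} shows that (a) implies (c), and \eqref{PP} shows that (c) implies (b). If (b) holds with
constant $C_b$, then \eqref{PP} with $F(E)=\E^{-E/\lambda^2}$ gives $B(V)\le2\pi\E C_b$.

Now let $B(V)<\infty$. Then $\rho_\lambda$ is bounded, $\lambda^{-1}\Omega(t\lambda)\le2M(V)/(t\lambda^2)$ by
\eqref{Omega}, and $\int_\Sigma d\lambda/\lambda\le4\log3$. Hence Lemma~\ref{lem:ker} yields
\[
\int_0^\infty|K_\lambda|\frac{d\lambda}\lambda\le C\int_0^{t^{-1/2}}d\lambda
+Ct^{-1/2}\Big(1+\int_{t^{-1/2}}^\infty\frac{d\lambda}{t\lambda^3}\Big)\le Ct^{-1/2}.
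\]
This is \eqref{full-all}. It implies (a), and it implies (d) by \cite[Theorem~1.2]{KT}.

Finally assume (d). Choose a Schwartz function $g$ with $\int g(t)\E^{-\I tE}dt=1$ for $0\le E\le1$. For $f$ in the
range of $\Pi_\lambda$ we have $f=\int\lambda^2g(\lambda^2t)\E^{-\I tH}f\,dt$. H\"older's inequality gives
$\|f\|_{L^\infty}\le C\lambda^{1/2}\|f\|_{L^2}$. Since
$\|\Pi_\lambda\|_{L^1\to L^\infty}=\|\Pi_\lambda\|_{L^2\to L^\infty}^2$, we again have $B(V)<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By the preceding proof it suffices to bound $M(V)$ and $B(V)$. Note that by \eqref{scat} $|\psi_\pm|$ is at most
twice the larger of the numbers $\sup_{x\ge0}|f_+|$ and $\sup_{x\le0}|f_-|$.

i) We have $M(V)\le\int|y||V|\,dy$. The Volterra equation and $|\sin(ks)/k|\le|s|$ give
$|f_\pm(x,k)|\le\exp\int|y||V|\,dy$ for $\pm x\ge0$.

ii) For $f$ in the range of $\Pi_\lambda$ we have
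$\|f\|_{L^\infty}^2\le\|f\|_{L^2}\|f'\|_{L^2}\le\lambda\|f\|_{L^2}^2$. So $B(V)\le2\pi$.

iii) We use the classical argument of Sonin and P\'olya. Let $V$ be finite and nondecreasing, hence nonpositive, on
$[x_0,\infty)$. The function $|f_+|^2+|f_+'|^2/(k^2-V)$ has differential $|f_+'|^2\,d(k^2-V)^{-1}\ge0$ there and
tends to $2$. So for $k\le1$ both $f_+$ and $f_+'$ are uniformly bounded on $[x_0,\infty)$, and by Gronwall's
inequality on $[0,\infty)$. The same holds for $f_-$ on $(-\infty,0]$.
\end{proof}

\section{The Schr\"odinger equation (non-resonant case)}\label{lln-sec}

Here we prove Theorem~\ref{Main-new}. For $V\in L^1_1$ one has $|f_\pm(x,k)|\le C(1+|x|)$, and $W(f_-,f_+)$ extends
continuously to $k=0$ (see \cite{DT}). In the non-resonant case the Wronskian does not vanish there, so
$|T(k)|\le Ck$. Thus $|\Psi(x,k)|\le Ck(1+|x|)$. Since $\Psi$ is also bounded,
\[
\rho_\lambda(x)\le C\min\big(1,\lambda(1+|x|)\big).
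\]
We insert this into Lemma~\ref{lem:ker}. The terms without $1_\Sigma$ contribute to
$\int|K_\lambda|\,d\lambda/\lambda$ at most $C(1+|x|)(1+|y|)$ times
\[
\int_0^{t^{-1/2}}\lambda^2d\lambda+t^{-5/2}\int_{t^{-1/2}}^\infty\frac{d\lambda}{\lambda^3}
+t^{-1/2}\int_0^\infty\Omega(t\lambda)\,d\lambda=t^{-3/2}\Big(\frac56+2\int_\R|x||V|\,dx\Big),
\]
where we used \eqref{Omega}. For $\lambda\in\Sigma$ we have $\lambda\le2\max(|x|,|y|)/t$, and therefore
\[
\rho_\lambda(x)\rho_\lambda(y)\le C\lambda\big(1+\min(|x|,|y|)\big)\le Ct^{-1}(1+|x|)(1+|y|).
\]
Since $\int_\Sigma d\lambda/\lambda\le4\log3$, we conclude that
\[
|[\E^{-\I tH}P_c](x,y)|\le Ct^{-3/2}(1+|x|)(1+|y|),\qquad t>0,
\]
and Theorem~\ref{Main-new} is proved.

\section{Necessary and sufficient conditions}\label{char-sec}

In this section $V^-\in L^1_1$, and constants may depend on $V$. Theorem~\ref{Main} is a consequence of the
following two results.

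\begin{theorem}\label{th:nec}
If $\Psi$ is bounded, then $M(V)<\infty$.
\end{theorem}

\begin{theorem}\label{th:zero}
Let $M(V)<\infty$. Then $\Psi$ is bounded if and only if condition {\rm(ii)} of Theorem~\ref{Main} holds.
\end{theorem}

Indeed, if \eqref{full} holds, then $\Psi$ is bounded by Lemma~\ref{lem:nec}, and the two theorems give (i) and
(ii). Conversely, (i) and (ii) imply that $\Psi$ is bounded, and Theorem~\ref{Main-eq} gives \eqref{full}.

Fix $R_0\ge1$ such that
\begin{equation}\label{R0}
\int_{|x|>R_0}|x|V^-(x)\,dx\le\tfrac14 .
\end{equation}
Let $Q$ be the quadratic form of $H$. If $f\in H^1$ vanishes on $[-R_0,R_0]$, then
$|f(x)|^2\le|x|\|f'\|_{L^2}^2$, and hence $Q(f)\ge\frac34\|f'\|_{L^2}^2$. Imposing Dirichlet conditions at $\pm R_0$
we see that $H$ has only finitely many negative eigenvalues. So $1-P_c$ has finite rank. After increasing $R_0$ we
may assume that
\begin{equation}\label{half}
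\|P_cf\|_{L^2}^2\ge\tfrac12\|f\|_{L^2}^2\qquad\text{if $f=0$ on $[-R_0,R_0]$}.
\end{equation}

\subsection{Decay of the potential}
We prove Theorem~\ref{th:nec}. By symmetry it is enough to show that $\int_R^\infty V^+dx=\mathcal O(1/R)$.
For an interval $I=(a,b)$ with $a\ge R_0$ let $\Lambda=\Lambda(I)$ be the lowest Dirichlet eigenvalue on $I$. Let
$\phi\ge0$ be the normalized eigenfunction, extended by zero. By the above, $\Lambda(I)\ge|I|^{-2}$.

{\it Step i)} We show that
\begin{equation}\label{key}
\Lambda(I)\le C_0|I|\big(\phi'(a)^2+\phi'(b)^2\big).
\end{equation}
Green's formula gives
\[
(k^2-\Lambda)\int_I\phi\,\Psi\,dx=\phi'(b)\Psi(b,k)-\phi'(a)\Psi(a,k).
\]
Put $\eta=|\phi'(a)|+|\phi'(b)|$. We have $\|\phi\|_{L^1}^2\le|I|$ and
$|k^2-\Lambda|\ge\sqrt\Lambda\,|k-\sqrt\Lambda|$. Since $\Psi$ is bounded, \eqref{half} and \eqref{PP} imply
\[
\frac12\le\frac1{2\pi}\int_0^\infty\Big|\int_I\phi\,\Psi\,dx\Big|^2dk
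\le C\int_\R\min\Big(|I|,\frac{\eta^2}{\Lambda s^2}\Big)ds=4C\eta\sqrt{|I|/\Lambda}.
\]
This is \eqref{key}.

{\it Step ii)} Next we show that
\begin{equation}\label{por}
\Lambda(I)\le C_1|I|^{-2}.
\end{equation}
The eigenvalue is continuously differentiable in the endpoints, with $\partial_a\Lambda=\phi'(a)^2$ and
$\partial_b\Lambda=-\phi'(b)^2$ (Hadamard's formula, see \cite{KZ}). For concentric intervals of radius $r$,
\eqref{key} thus says that $d\Lambda/dr\le-\Lambda/(2C_0r)$. With $K=8^{2C_0}$ we obtain
\begin{equation}\label{rev}
\Lambda(KI)\le\tfrac18\Lambda(I)\qquad\text{if }KI\subset(R_0,\infty),
\end{equation}
where $KI$ is the concentric interval of length $K|I|$.

Now we use the IMS localization formula. Let $r=\frac\pi2\Lambda(I)^{-1/2}$. Put $\chi_y(x)=\cos\frac{\pi(x-y)}{2r}$
for $|x-y|\le r$, and $\chi_y(x)=0$ otherwise. Then
$Q(\chi_y\phi)=\Lambda\|\chi_y\phi\|_{L^2}^2+\|\chi_y'\phi\|_{L^2}^2$, and integration in $y$ gives
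\[
\int Q(\chi_y\phi)\,dy=2\Lambda\int\|\chi_y\phi\|_{L^2}^2\,dy .
\]
So there is an interval $I_1\subset I$ with $|I_1|\le\pi\Lambda(I)^{-1/2}$ and $\Lambda(I_1)\le2\Lambda(I)$. Apply
\eqref{rev} to $I_1$ and put $A=\pi K/2$. It follows that enlarging $I$ by $A\Lambda(I)^{-1/2}$ on both sides
divides $\Lambda$ by at least $4$, provided that the enlarged interval lies in $(R_0,\infty)$.

Let $I=(x_0-R,x_0+R)$ and $d(s)=\Lambda((x_0-s,x_0+s))^{-1/2}$ for $0<s\le R$. Then $d$ is increasing, and
$d(s+Ad(s))\ge2d(s)$ whenever $s+Ad(s)\le R$. Set $s_0=R/2$ and $s_{j+1}=s_j+Ad(s_j)$, and let $n$ be the first
index with $s_{n+1}>R$. Then
\[
\frac R2<A\sum_{j=0}^nd(s_j)\le2Ad(s_n)\le2Ad(R),
\]
which proves \eqref{por}.

{\it Step iii)} Take $a=R_0$ and $b\ge2a$, so that $b^{-2}\le\Lambda\le4C_1b^{-2}$. Fix $\eps\in(0,\frac12]$ with
$4C_1\eps^2\le\frac12$. Let $c$ be one of the endpoints $a,b$. We regard all functions on $I$ as functions of
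$s=|x-c|\in[0,\eps b]$. In both cases $s\le x$, so \eqref{R0} gives
\[
\int_0^{\eps b}s(V^-+\Lambda)\,ds\le\tfrac12 .
\]
Hence the solution of $w''=-(V^-+\Lambda)w$, $w(0)=0$, $w'(0)=1$, satisfies $s/2\le w\le s$. The quotient
$q=\phi/w$ obeys
\[
(w^2q')'=V^+w^2q,\qquad q(0)=|\phi'(c)|,\qquad (w^2q')(0)=0 .
\]
Therefore $q\ge q(0)$, and
\[
q(s)\ge q(0)\int_0^s\frac1{w(r)^2}\int_0^rV^+w^2\,dr'\,dr\ge\frac{q(0)}8\int_0^{s/2}rV^+dr .
\]
With $N_c=\int_0^{\eps b/4}rV^+dr$ we get $\phi(s)\ge\frac1{16}s|\phi'(c)|N_c$ for $\eps b/2\le s\le\eps b$. Since
$\phi$ is normalized, $b^3\phi'(c)^2N_c^2\le C$. By \eqref{key}, $b^3\phi'(c)^2\ge1/(2C_0)$ for at least one of the
endpoints. Thus
\[
\min\Big(\int_0^{\eps b/4}rV^+(a+r)\,dr,\ \int_0^{\eps b/4}rV^+(b-r)\,dr\Big)\le C,\qquad b\ge2a .
\]
If the first integral remains bounded as $b\to\infty$, then $\int_a^\infty xV^+dx<\infty$ and we are done. Otherwise
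it tends to infinity, and the second integral is at most $C$ for all large $b$. Then
\[
\int_{(1-\eps/4)b}^{(1-\eps/8)b}V^+dx\le\frac{8C}{\eps b}.
\]
Summing over a geometric sequence of $b$ gives $\int_R^\infty V^+dx=\mathcal O(1/R)$. This proves
Theorem~\ref{th:nec}.

\subsection{The condition at zero energy}
We prove Theorem~\ref{th:zero}.

{\it Step i)} We first describe the solutions of $-u''+Vu=0$ on $[R_0,\infty)$. By \eqref{R0} the equation
$w(x)=1-\int_x^\infty(s-x)V^-(s)w(s)\,ds$ has a solution with $\frac34\le w\le1$, $0\le w'\le1/(4x)$, and
$w''=-V^-w$. The substitution $u=wg(\xi)$, $\xi=\int_{R_0}^xw^{-2}ds\le2x$, leads to
\[
\ddot g=w^4V^+g,
\]
where the dot denotes $d/d\xi$. The solution with $g_1(0)=0$, $\dot g_1(0)=1$ is convex and increasing. The
solution $g_0=g_1\int_\xi^\infty g_1^{-2}$ is positive and, by convexity of $g_1$, at most $1/\dot g_1$. Being
convex and bounded, $g_0$ is nonincreasing with $\dot g_0\to0$. Moreover,
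\[
g_0g_1\le\xi,\qquad 0\le-\dot g_0=\int_\xi^\infty w^4V^+g_0\,d\xi'\le g_0M(V)/x .
\]
Hence $u_+=wg_0$ and $v=wg_1$ satisfy $W(u_+,v)=1$ and, for $x\ge s\ge R_0$,
\begin{equation}\label{zero}
0<u_+(x)\le2u_+(s),\qquad 0\le u_+(x)v(x)\le2x,\qquad|u_+'(x)|\le Cu_+(x)/x .
\end{equation}
The solution $u_+$ has a limit at $+\infty$. Since $v$ is unbounded, every solution which is bounded at $+\infty$
is a multiple of $u_+$. We extend $u_+$ and $v$ to $\R$, and we define $u_-$ in the same way at $-\infty$.

{\it Step ii)} Let $\eps>0$ be small, let $k\le\eps/R_0$, and put $L=\eps/k$. Constants in this step do not depend
on $\eps$ and $k$. For a solution of $H\psi=k^2\psi$ write
\[
n(\psi)=\sum_\pm\big(|\psi(\pm L)|+L|\psi'(\pm L)|\big).
\]
Let $m_\pm=|u_\pm(\pm L)|$ and $m=m_++m_-$. Let $\phi_\pm$ be the solution of $H\phi=k^2\phi$ with the same Cauchy
data as $u_\pm$ at $\pm L$, and put $W_0=W(\phi_-,\phi_+)$.

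On $[-R_0,\infty)$ set $U(x)=u_+(\max(x,R_0))$ and $Y(x)=(1+|x|)/U(x)$. By \eqref{zero} the kernel
$\Gamma(x,s)=u_+(s)v(x)-v(s)u_+(x)$ satisfies $|\Gamma(x,s)|\le CU(s)Y(x)$ for $s\le x$. Also
$k^2\int_{-R_0}^LUY\,ds\le C\eps^2$. So iteration of
\[
\phi_+(x)=u_+(x)-k^2\int_x^L\Gamma(s,x)\phi_+(s)\,ds
\]
gives
\begin{equation}\label{close}
|\phi_+-u_+|\le C\eps^2U\ \text{ on }[-R_0,L],\qquad|\phi_+'-u_+'|\le C\eps^2\ \text{ on }[-R_0,R_0].
\end{equation}
The analogous bounds hold for $\phi_-$.

Choose a solution $\vartheta$ of $H\vartheta=k^2\vartheta$ with $W(\phi_+,\vartheta)=1$ and with Cauchy data at $0$
bounded by $C$. Iteration of the Volterra equation starting at $0$ gives $|\vartheta|\le CY\le CL/m_+$ on $[0,L]$.
Evaluating the Wronskian at $L$ and using \eqref{zero}, we get $|\vartheta'(L)|\le C/m_+$. Now
$\phi_-=W(\phi_-,\vartheta)\phi_+-W_0\vartheta$, where $|W(\phi_-,\vartheta)|\le C$. Together with the symmetric
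argument for $\phi_+$ this yields
\begin{equation}\label{phi}
\max_{|x|\le L}|\phi_\mp|\le C\Big(1+\frac{L|W_0|}{m_\pm}\Big),\qquad
n(\phi_\mp)\le C\Big(m+\frac{L|W_0|}{m_\pm}\Big).
\end{equation}
Every solution satisfies $W_0\psi=W(\psi,\phi_+)\phi_-+W(\phi_-,\psi)\phi_+$, and
$|W(\psi,\phi_\pm)|\le Cm_\pm n(\psi)/L$ by \eqref{zero}. If $W_0\ne0$, we conclude that
\begin{equation}\label{max}
\max_{|x|\le L}|\psi|\le C\Big(1+\frac m{L|W_0|}\Big)n(\psi).
\end{equation}

It remains to find the size of $W_0$. By \eqref{close}, $W_0=W(u_-,u_+)+\mathcal O(\eps^2)$. If $u_+$ and $u_-$ are
linearly dependent, we normalize $u_-$ so that $u_-=u_+=:u$. In this case
\[
W(u,\phi_+)(x)=k^2\int_x^Lu\phi_+ds,\qquad W(u,\phi_-)(x)=-k^2\int_{-L}^xu\phi_-ds .
\]
We evaluate the identity $uW_0=\phi_-W(u,\phi_+)-\phi_+W(u,\phi_-)$ at $R_0$ and use \eqref{close}. The result is
\begin{equation}\label{W0}
W_0=\frac{\eps^2}{L^2}\big(1+\mathcal O(\eps^2)\big)N(L),\qquad N(L)=\int_{-L}^Lu^2dx .
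\end{equation}

{\it Step iii)} Now fix a sufficiently small $\eps$. By \eqref{en} and the remark following it, $\Psi$ is bounded
if and only if
\begin{equation}\label{mp}
\max_{|x|\le L}|\psi|\le Cn(\psi)
\end{equation}
for all small $k$ and all solutions of $H\psi=k^2\psi$.

If $u_+$ and $u_-$ are independent, then (ii) holds trivially. Moreover, $|W_0|$ is bounded below and $m$ is
bounded, so \eqref{max} gives \eqref{mp}.

Let $u_+=u_-=u$. By \eqref{W0}, $m/(L|W_0|)$ is comparable to $Lm/N(L)$. Condition (ii) says that either $u$ has a
nonzero limit at one end, in which case $N(L)\ge L/C$, or $m=\mathcal O(1/L)$. In both cases $Lm/N(L)$ is bounded,
and \eqref{max} gives \eqref{mp}.

Conversely, suppose that \eqref{mp} holds and that $u\to0$ at both ends. Apply \eqref{mp} to $\phi_-$ if
$m_+\ge m_-$, and to $\phi_+$ otherwise. Since $|\phi_\pm(R_0)|\ge u(R_0)/2$, \eqref{phi} and \eqref{W0} give
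\[
1\le C\Big(m+\frac{N(L)}{Lm}\Big).
\]
As $m\to0$, we get $m\le CN(L)/L$ for all large $L$. Since $N'\le m^2$, this implies $-(1/N)'\le CL^{-2}$. If $N$
were unbounded, integration over $[L,\infty)$ would give $N(L)\ge L/C$, which contradicts $u\to0$. So $N$ is
bounded, and $m=\mathcal O(1/L)$. This is (ii). Theorem~\ref{th:zero}, and with it Theorem~\ref{Main}, is proved.

\appendix
\section{An estimate in the complex plane}

The following lemma was used in Step iii) of the proof of Theorem~\ref{MT}. Its constant does not depend on the
potential. The proof combines two classical tools, the Hermite--Biehler monotonicity of entire functions and
Kolmogorov's inequality for Herglotz functions.

\begin{lemma}\label{lem:app}
Let $V\in L^1(-L,L)$ be real, let $\alpha,\beta$ be given by \eqref{ab}, and let $0<\delta_0\le1$. Suppose that for
$|z-1|<\delta_0$ the equation $-u''+Vu=zu$ has solutions $\bv=(v_+,v_-)$, holomorphic in $z$, with
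$\alpha(v_+)=(1,0)$ and $\alpha(v_-)=(0,1)$. Suppose also that the matrix $S(z)$ with columns $\beta(v_\pm)$ has
norm at most $2$. Then for $|x|\le L$
\[
\sup_{|z-1|\le\delta_0/2}|\bv(x,z)|^2\le C(\delta_0)\int_{1-\delta_0}^{1+\delta_0}|\bv(x,E)|^2dE .
\]
\end{lemma}

\begin{proof}
Fix $x$. Let $\phi_\pm(\cdot,z)$ be the solutions with $\phi_\pm(\pm L)=1$ and $\phi_\pm'(\pm L)=\pm\I$, so that
$\alpha_\pm(\phi_\pm)=0$. Since $(\im\overline{\phi_\pm}\phi_\pm')'=-\im z\,|\phi_\pm|^2$, we have
$\pm\im(\overline{\phi_\pm}\phi_\pm')\ge1$ for $\im z\ge0$. This has two consequences.

First, all zeros of $\phi_\pm(x,\cdot)$ lie in the lower half-plane. These are entire functions of order at most
$\frac12$, so Hadamard's factorization gives
\[
|\phi_\pm(x,E+\I\eta)|\ge|\phi_\pm(x,E)|,\qquad E\in\R,\ \eta\ge0.
\]
Second, the function
\[
g(z)=\Big(\frac{\phi_-'(x,z)}{\phi_-(x,z)}-\frac{\phi_+'(x,z)}{\phi_+(x,z)}\Big)^{-1}
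\]
is holomorphic with positive imaginary part on the closed upper half-plane. Evaluating the Wronskian at $\pm L$
gives $W(\phi_+,\phi_-)=-2\I\alpha_\pm(\phi_\mp)$. Hence
$v_\pm=\phi_\mp/\alpha_\pm(\phi_\mp)=-2\I g/\phi_\pm$ at the point $x$, and
\begin{equation}\label{vert}
|\bv(x,E+\I\eta)|\le|\bv(x,E)|\,\frac{|g(E+\I\eta)|}{|g(E)|},\qquad\eta\ge0,\quad|E+\I\eta-1|<\delta_0 .
\end{equation}

For $s=\pm\frac12$ the function $\re\,(-\I g)^s$ is positive and harmonic, and it lies between $2^{-1/2}|g|^s$ and
$|g|^s$. Its value at $1+2\I$ is at least its Poisson integral over the line $\im z=\eta$. Therefore
\begin{equation}\label{Kol}
\int_0^2|g(E+\I\eta)|^sdE\le C|g(1+2\I)|^s,\qquad0\le\eta\le1 .
\end{equation}
Let $p=2/9$. We raise \eqref{vert} to the power $p$, integrate in $E$, and apply H\"older's inequality with
exponents $9,\frac94,\frac94$. By \eqref{Kol} the powers of $|g(1+2\I)|$ cancel. After integration in $\eta$ we get
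\[
\iint\limits_{|z-1|<\delta_0,\ \im z>0}|\bv(x,z)|^pdE\,d\eta
\le C\Big(\int_{1-\delta_0}^{1+\delta_0}|\bv(x,E)|^2dE\Big)^{p/2}.
\]
The functions $\overline{v_\pm(\cdot,z)}$ solve the equation with parameter $\overline z$, and
$\alpha(\overline u)=\overline{\beta(u)}$. So $\|S\|\le2$ implies $|\bv(x,z)|\le2|\bv(x,\overline z)|$, and the same
integral bound holds over the lower half of the disc. Since $|\bv(x,\cdot)|^p$ is subharmonic, the mean value
inequality completes the proof.
\end{proof}

\end{document}
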